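\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\prob{\mathrm{Prob}}
\newcommand\E{\mathbf{E}}
\newcommand\tr{\mathrm{tr}\,}
\newcommand\cov{\mathrm{Cov}}
\newcommand\bits{\{0,1\}}
\newcommand\prf{\noindent{\bf Proof :} }
\newcommand\qed{\begin{flushright}{\bf q.e.d.}\end{flushright}}

\begin{document}

\title{Negation gates as local oracles and\\
lower bounds for circuits with almost $\log n$ negations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Markov (1958) and Fischer (1975), $\lceil\log(n+1)\rceil$
negation gates suffice for every polynomial size circuit. For explicit
single-output functions, super-polynomial lower bounds were known for circuits
with up to $\frac16\log\log n$ negations (Amano and Maruoka), and it was
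open whether the number can be raised to $\Omega(\log n)$.

We raise it to $\log n-\log\log n-\omega(1)$. We give a monotone function in NP
with $O(n)$ variables such that each circuit of size $s$ computing it has at
least $\log n-\log\log(ns)-O(1)$ negations. We also give a monotone function
in P for which polynomial size circuits need $\log n-O(\log\log n)$
negations, and we prove an asymptotically optimal bound for the clique function.
Further, we give a monotone function in NP whose correlation under the uniform
distribution with any polynomial size monotone circuit is at most
$(\log n)^{O(1)}/\sqrt n$. Rossman proved such bounds for monotone $NC^1$
and left the case of circuits open.

In the proofs a negation resembles a local oracle in the sense of
Kraj\'{\i}\v{c}ek (2016): it affects a pair of inputs only if the pair lies in one
of a few rectangles, and we show that these have small measure.
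\end{abstract}

Take Boolean circuits with binary $\wedge$ and $\vee$, with $\neg$ allowed
anywhere, and with free constants. The {\em size} $s\geq1$ of a circuit is
the number of its gates, and the circuit is {\em monotone} if it has no
negation gate. Logarithms are binary. Markov \cite{Mar} proved that
$\lceil\log(n+1)\rceil$ negations suffice for any function of $n$ variables, and
Fischer \cite{Fis} showed that this can be achieved with a polynomial increase
in size. Hence the number $t$ of negations, ranging from $0$ to about $\log n$,
measures the distance from monotone circuits, for which Razborov \cite{Raz}
proved super-polynomial lower bounds, to general circuits. The problem we
address is how large $t$ can be in a super-polynomial lower bound for an
explicit function; see \cite[Chpt.10]{Juk-book} for a survey.

Amano and Maruoka \cite{AM} reached $t=\frac16\log\log n$ for the clique
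function. As far as we know this is the best published value for unrestricted
circuits with one output. Larger values are known in two other settings.
Jukna \cite{Juk} reached $\log n-O(\log\log n)$ for a function with many
outputs, formed by disjoint copies of a hard monotone function. Rossman
\cite{Ros15} reached $(\frac12-o(1))\log n$ for circuits of logarithmic depth.
He derived this from correlation bounds under the uniform distribution against
monotone $NC^1$, and he left open such bounds against polynomial size monotone
circuits.

Our approach resembles randomized feasible interpolation of
Kraj\'{\i}\v{c}ek \cite{Kra}. That method tolerates steps which a monotone
circuit cannot perform, provided that the pairs of inputs on which they
matter are confined to combinatorial rectangles. These steps become calls to
a {\em local oracle}, and the measure of the rectangles is its {\em locality}.
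Negation gates admit a similar description. A circuit
with $t$ negations gives fewer than $2^{t+1}$ rectangles, each defined by a
small monotone circuit. For a disjunction of $N$ disjoint copies of a suitable
function we define a distribution on pairs under which every such rectangle
has measure $O(1/N)$. As the rectangles have to cover half of the pairs, we get
$2^t=\Omega(N)$.

The use of disjoint copies comes from \cite{Juk}, and counting changes along
a chain of inputs goes back to \cite{Mar}. Comparing a planted pattern
with added random noise is an idea of Rossman \cite{Ros14}. What makes the
combination work is a pattern with bounded independence, as in Harnik and Raz
\cite{HR}. It can be compared with noise that involves only
polylogarithmically many variables, and this leaves room for an almost linear
number of steps in the chain.

We do not determine the threshold exactly. For monotone functions with
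polynomial size circuits $\log n-O(1)$ negations are enough
(Theorem \ref{upper}), so an additive gap of $\log\log n$ remains. For our
function in P the gap is larger by a constant factor.

\medskip

The sections are arranged as follows. Section \ref{prelim} extracts the
rectangles from a circuit and Section \ref{local} bounds their measure, assuming
a property that we call domination. Section \ref{sparse} establishes domination
by the approximation method and gives the bounds for a function in P and for
cliques. Section \ref{uniform} treats the uniform distribution.
Section \ref{dense} proves a sharper domination theorem, from which
Section \ref{trade} derives the trade-off between size and negations.
Section \ref{remarks} contains a few remarks.

\section{Preliminaries on negations} \label{prelim}

We identify strings in $\bits^m$ with subsets of $[m]$. A {\em $p$-random} set
contains each element independently with probability $p$.

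Let $C$ be a circuit of size $s$ with $t$ negation gates, numbered in a
topological order. For $0\le j\le t$ and $\alpha\in\bits^j$ replace the first
$j$ negation gates by the constants $\alpha_1,\dots,\alpha_j$. Let $D_\alpha$ be
the resulting subcircuit that computes the input of the $(j+1)$-st negation gate, or
the output of $C$ if $j=t$. It is monotone and has size at most $s$. Put
$$
R_\alpha\ :=\ D_\alpha^{-1}(1)\times D_\alpha^{-1}(0)\ .
$$
There are $2^{t+1}-1$ of these rectangles. Those with $|\alpha|<t$ play the
role of the oracle rectangles of \cite{Kra}. If $u\geq v$ and $(u,v)$ avoids them,
then $C$ acts on $u$ and on $v$ as one and the same monotone circuit.
Decompositions of this kind are used in \cite{AM,Ros15}.

\begin{lemma} \label{cover}
If $u\geq v$ and $C(u)\neq C(v)$ then $(u,v)\in R_\alpha$ for some $\alpha$.
\end{lemma}

\prf
Otherwise $D_\alpha(u)=D_\alpha(v)$ for all $\alpha$, because $D_\alpha$ is
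monotone. By induction on $j$, the $j$-th negation gate then has the same value on
$u$ and on $v$. Hence so does the output.
\qed

\begin{definition}
Let $x$ and $\tau$ be random elements of $\bits^m$. We say that $\tau$
{\em $(s,\epsilon)$-dominates} $x$ if every monotone circuit $D$ of size at
most $s$ satisfies
$$
\prob[D(x)=1]\ \le\ 3\,\prob[D(\tau)=1]+\epsilon\ .
$$
\end{definition}

\section{The locality of negations} \label{local}

Let $g$ be a monotone function of $m$ variables, let $x,\tau$ be random
elements of $\bits^m$ and let $N,s\geq1$. We shall refer to the following
set-up conditions:
\begin{equation} \label{c1}
\prob[g(x)=1]\ \geq\ 3/4\ ,
\end{equation}
\begin{equation} \label{c2}
\prob[g(\tau)=1]\ \le\ 1/(4N)\ ,
\end{equation}
\begin{equation} \label{c3}
\tau\ \ (s,1/N)\mbox{-dominates}\ \ x\ .
\end{equation}
Note that (\ref{c2}) implies $g(\overline0)=0$. Define a function of $N$ disjoint
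blocks of $m$ variables:
$$
g^{\vee N}(z_1,\dots,z_N)\ :=\ g(z_1)\vee\dots\vee g(z_N)\ .
$$
Take independent copies $\tau_1,\dots,\tau_N$ of $\tau$, independent also of
$x$, and put
$$
v_i:=(\tau_1,\dots,\tau_i,\overline0,\dots,\overline0)\ ,\qquad
u_i:=(\tau_1,\dots,\tau_{i-1},x,\overline0,\dots,\overline0)\ .
$$
Let $(u,v):=(u_i,v_{i-1})$ for a uniformly random $i\in[N]$. Clearly $u\geq v$.

\begin{lemma} \label{measure}
Assume (\ref{c3}) and let $D$ be a monotone circuit of size at most $s$. Then
$$
\prob[D(u)=1\wedge D(v)=0]\ \le\ 4/N\ .
$$
\end{lemma}

\prf
Fix $i$ and any values of $\tau_1,\dots,\tau_{i-1}$ for which $D(v_{i-1})=0$.
Substitute them into $D$, substitute zeros for the blocks after the $i$-th one,
and apply (\ref{c3}) to the resulting circuit. Averaging over the fixed values gives
$$
\prob[D(u_i)>D(v_{i-1})]\ \le\ 3\,\prob[D(v_i)>D(v_{i-1})]+1/N\ .
$$
As $v_0\le v_1\le\dots\le v_N$, at most one of the events $D(v_i)>D(v_{i-1})$
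occurs. Hence the right-hand sides sum over $i$ to at most $4$.
\qed

\begin{theorem} \label{chain}
Assume the set-up conditions (\ref{c1})--(\ref{c3}). Then every circuit of size at
most $s$ computing $g^{\vee N}$ has at least $\log N-4$ negations.
\end{theorem}

\prf
By (\ref{c1}) and (\ref{c2}), with probability at least $1/2$ the circuit
accepts $u$ and rejects $v$. If it has $t$ negations, Lemmas \ref{cover} and
\ref{measure} give $1/2\le2^{t+1}\cdot4/N$.
\qed

\section{Sparse noise, a function in P and cliques} \label{sparse}

The next lemma is proved by the approximation method \cite{Raz}, in the form
developed in \cite{HR,Ros14,CKR}. We need the error to be additive and
exponentially small, so we include the proof.

\begin{lemma} \label{dom1}
Let $d\geq1$ and let $x$ be a random subset of $[m]$ with
$\prob[T\subseteq x]\le q^{|T|}$ whenever $|T|\le2d$. Assume that
$$
p\ :=\ 20\,d^2\lceil\log(m+1)\rceil\,q\ \le\ 1\ .
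$$
Then a $p$-random set $\tau$ $(s,4s2^{-d})$-dominates $x$, for every $s$.
\end{lemma}

\prf
Put $p_0:=4dq$ and $\epsilon_0:=(m+1)^{-3d}$, and let $\sigma$ be $p_0$-random.

\medskip\noindent
{\bf Claim 1:} {\em Let $\nu$ give non-negative weights of total $a>0$ to sets of size at most
$2d$. Assume that for every $S$ the supersets of $S$ have total weight at most
$(2q)^{|S|}$. Then $\sigma$ contains a set of positive weight with probability at
least $a/e$.}

\smallskip
Let $Z:=\sum_{T\subseteq\sigma}\nu(T)p_0^{-|T|}$. Then $\E Z=a$ and
$$
\E Z^2=\sum_{T,T'}\nu(T)\nu(T')p_0^{-|T\cap T'|}\le
\sum_T\nu(T)\sum_{S\subseteq T}(2q/p_0)^{|S|}\le
a\Big(1+\frac1{2d}\Big)^{2d}\le ea\ .
$$
The claim follows, as $\prob[Z>0]\geq(\E Z)^2/\E Z^2$.

\medskip
Call a monotone function $f$ {\em closed} if, for all $|T|\le2d$, the inequality
$\prob[f(\tau\cup T)=0]\le\epsilon_0$ implies $f(T)=1$.

\medskip\noindent
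{\bf Claim 2:} {\em For $j\le2d$, a closed function $f$ has at most $(2q)^{-j}$
minterms of size $j$.}

\smallskip
Assume that the family $\cal F$ of these minterms is larger. Take a maximal set
$S$ contained in at least $(2q)^{|S|}|{\cal F}|$ members of $\cal F$. Then
$|S|<j$. By the maximality of $S$, the uniform distribution on the sets $T\setminus S$, for
$S\subseteq T\in\cal F$, satisfies the hypothesis of Claim 1 with $a=1$. The union of
$L:=5d\lceil\log(m+1)\rceil$ independent copies of $\sigma$ is $p'$-random for
some $p'\le p$. Hence
$$
\prob[f(\tau\cup S)=0]\ \le\ (1-1/e)^L\ \le\ \epsilon_0\ .
$$
So $f(S)=1$, although $S$ is a proper subset of a minterm. This proves the claim.

\medskip
Let $D$ be a monotone circuit of size at most $s$. We assign to each of its nodes
a monotone DNF with terms of size at most $d$. Variables and constants are assigned to
themselves. At a gate, apply its connective to the two DNFs already assigned.
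The result has minterms of size at most $2d$. As long as it is not closed, add as
a new term some $T$ violating the definition. There are at most $(m+1)^{2d}$
additions and each changes the value at $\tau$ with probability at most
$\epsilon_0$, so the total is at most $2^{-d}$. Then delete all minterms of size above $d$.
By Claim 2 this changes the value at $x$ with probability at most
$\sum_{j>d}(2q)^{-j}q^j\le2^{-d}$.

Additions can only raise values and deletions can only lower them. Thus the DNF $f$
assigned to the output satisfies
$$
\prob[D(x)=1]\le\prob[f(x)=1]+s2^{-d}\ ,\qquad
\prob[f(\tau)=1]\le\prob[D(\tau)=1]+s2^{-d}\ .
$$
Let $\nu(T)$ be the probability that $T$ is the first term of $f$ contained in $x$.
Claim 1 applies to $\nu$ and gives $\prob[f(x)=1]\le e\,\prob[f(\tau)=1]$.
\qed

Let $Q$ be a large power of $2$. Put $m:=Q^2$, $d:=\lfloor Q^{1/4}\rfloor$ and
$q:=1/Q$, and take $p$ from Lemma \ref{dom1}, so that
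$p=\Theta(Q^{-1/2}\log Q)$. Identify $[m]$ with ${\bf F}_Q\times{\bf F}_Q$ and define
$g_Q(z)=1$ iff
\begin{itemize}
\item $z$ contains the graph of a polynomial of degree less than $2d$, or
\item $|z|>2pm$.
\end{itemize}
This function is monotone. The algorithm of Guruswami and Sudan \cite{GS} lists in
polynomial time all polynomials of degree at most $k$ passing through more than
$\sqrt{k\ell}$ out of $\ell$ given points. As $\sqrt{2d\cdot2pm}<Q$, the function $g_Q$ is
computable in polynomial time.

\begin{theorem} \label{inP}
Let $n$ be large, let $Q$ be the power of $2$ with
$\log^8n\le Q<2\log^8n$, and let $N:=\lfloor n/Q^2\rfloor$. Then $g_Q^{\vee N}$
is a monotone function in P with at most $n$ variables. Every circuit of size at most
$n^{(\log n)/2}$ computing it has at least $\log n-16\log\log n-7$ negations.
\end{theorem}

\prf
Let $x$ be the graph of a uniformly random polynomial of degree less than $2d$, and
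let $\tau$ be $p$-random. Condition (\ref{c1}) is clear. The union bound and the Chernoff
bound give
$$
\prob[g_Q(\tau)=1]\ \le\ Q^{2d}p^Q+e^{-pm/3}\ \le\ 2^{-Q}\ ,
$$
which implies (\ref{c2}). The values of the polynomial are $2d$-wise independent, so
Lemma \ref{dom1} applies. As $d\geq\log^2n-1$, it gives (\ref{c3}) for
$s=n^{(\log n)/2}$. Now use Theorem \ref{chain} and $N\geq n/(8\log^{16}n)$.
\qed

We next improve the theorem of \cite{AM} for the clique function itself. For graphs on
$V$ vertices Markov's upper bound is $2\log V+O(1)$.

\begin{corollary}
There is $k=(\log V)^{O(1)}$ such that every circuit of size at most $V^{\log V}$
deciding whether a graph on $V$ vertices has a $k$-clique contains at least
$2\log V-O(\sqrt{\log V\log\log V})$ negations.
\end{corollary}

\prf
Take $Q$ as in Theorem \ref{inP} for $n:=V^2$. The proof of that theorem verifies
(\ref{c1})--(\ref{c3}) for all $N\le n$, with $s=V^{2\log V}$.

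Take a 3-CNF $\varphi(y,y')$ of size $Q^{O(1)}$, with $k-1\geq2$ clauses, such that
$g_Q(y)=1$ iff $\exists y'\varphi(y,y')$. Define a graph $G_z$ as follows. It has a vertex for
each clause and each satisfying assignment to the variables of that clause. Two such
vertices are adjacent if they belong to different clauses and the assignments are
compatible. One further vertex is adjacent to those assignments which set
$y_i=1$ only for indices $i$ with $z_i=1$. Then $G_z$ has a $k$-clique iff
$g_Q(y)=1$ for some $y\le z$, i.e.\ iff $g_Q(z)=1$. The graph has $h=Q^{O(1)}$ vertices and
each edge is a constant or a conjunction of at most three variables $z_i$.

Put $M:=\lfloor V/(h(h+1))\rfloor$. By Behrend's construction (see \cite{Alo}) there is
$X\subseteq[M]$ of size $M2^{-O(\sqrt{\log M\log h})}$ in which
$ax+bx'=(a+b)x''$, with $a,b\geq1$ and $a+b\le h$, holds only for $x=x'=x''$.
On the vertex set $[h]\times[(h+1)M]$ take the $N:=M|X|$ complete graphs
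$$
\{(i,c+ix)\ |\ i\in[h]\}\ ,\qquad c\in[M],\ x\in X\ .
$$
They are edge-disjoint. A triangle in their union with first coordinates $i<j<l$
yields an equation $(j-i)x+(l-j)x'=(l-i)x''$, so it lies inside one of them. Hence so
does every $k$-clique. Placing the graphs $G_{z_1},\dots,G_{z_N}$ on them turns a circuit for the
clique function into a circuit for $g_Q^{\vee N}$, with $O(V^2)$ new gates and no new
negation. Apply Theorem \ref{chain}.
\qed

\section{The uniform distribution} \label{uniform}

Let $Q$ be a power of $2$ and let $d\geq1$ be such that $K:=2d\log Q+1\le Q$. Fix
$A\subseteq{\bf F}_Q$ of size $K$ and identify $A\times{\bf F}_Q$ with $[n]$, where $n:=KQ$.
Let $Y(z)$ be the number of polynomials of degree less than $2d$ whose graph over $A$ is
contained in $z$. Put $h_{d,Q}(z)=1$ iff $Y(z)>0$. This is a monotone function in NP.

\begin{theorem} \label{avg}
Under the uniform distribution $\frac15\le\prob[h_{d,Q}=1]\le\frac12$, and every circuit
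$C$ of size $s\le2^d/n$ with $t$ negations satisfies
$$
|\cov(C,h_{d,Q})|\ \le\ O\big(2^t\,d^3\log^2n/\sqrt n\big)\ .
$$
\end{theorem}

\prf
Write $h$ for $h_{d,Q}$. We have $\E Y=Q^{2d}2^{-K}=1/2$. Let $Z$ be the number of zeros in
$A$ of a random polynomial of degree less than $2d$. Counting the subsets of the zero set gives
$$
\E\,2^Z\ \le\ \sum_{j<2d}\binom KjQ^{-j}+2^KQ^{-2d}\ \le\ e+2\ .
$$
Hence $\E Y^2=(\E Y)^2\,\E\,2^Z\le5/4$, and the bounds on $\prob[h=1]$ follow.

Take $p$ from Lemma \ref{dom1} for $m=n$ and $q=1/Q$. Then
$p\sqrt n=O(d^3\log^2n/\sqrt n)$, so we may assume $p\le1$. Let $z$ be uniform, let $x$
be the graph over $A$ of a random polynomial of degree less than $2d$, and let $\tau$ be $p$-random,
all three independent.

Let $D$ be a monotone circuit of size at most $3s$. By Harris' inequality \cite{Har},
non-decreasing functions have non-negative covariance under a product distribution. Both $h$ and
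$Y-h$ are non-decreasing, so
$$
0\ \le\ \cov(D,h)\ \le\ \cov(D,Y)\ =\ \tfrac12\,\prob[D(z\cup x)>D(z)]\ .
$$
For each fixed $z$ with $D(z)=0$ apply Lemma \ref{dom1} to the circuit $D(z\cup\cdot)$. This gives
$$
\prob[D(z\cup x)>D(z)]\ \le\ 3\big(\E D(z\cup\tau)-\E D(z)\big)+12/n\ .
$$
The set $z\cup\tau$ is $\frac{1+p}2$-random, so by Pinsker's inequality its statistical distance from
$z$ is at most $p\sqrt n$. Hence $0\le\cov(D,h)\le O(d^3\log^2n/\sqrt n)$.

Now take the circuits $D_\alpha$ associated with $C$. For $\alpha\in\bits^t$ let
$\alpha|j$ be its prefix of length $j$, and put
$$
U_\alpha:=D_\alpha\wedge\bigwedge_{j<t,\ \alpha_{j+1}=0}D_{\alpha|j}\ ,\qquad
W_\alpha:=\bigvee_{j<t,\ \alpha_{j+1}=1}D_{\alpha|j}\ .
$$
The difference $U_\alpha-(U_\alpha\wedge W_\alpha)$ equals $1$ if $C$ accepts and its negation gates
take the values $\alpha$, and it equals $0$ otherwise. So $C$ is the sum of these $2^t$ differences. For a fixed
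$\alpha$ all $D_{\alpha|j}$ are subcircuits of one monotone circuit of size at most $s$. Thus both terms of each difference
have monotone circuits of size at most $3s$, and the bound above applies to them.
\qed

Take $d:=\lfloor\log^2Q\rfloor$ and fix $\epsilon>0$. As $\E h\le1/2$, we have
$\prob[C\neq h]\geq\E h-2\cov(C,h)$. So circuits of size $n^{o(\log n)}$ with
$(\frac12-\epsilon)\log n$ negations predict $h$ no better than the constant $0$ does, up to $o(1)$.
For $t=0$ the factor $1/\sqrt n$ cannot be improved for balanced functions: every monotone function agrees
with a constant, a variable or the majority with probability $\frac12+\Omega(\log n/\sqrt n)$ \cite{OW}.

\section{Domination by the uniform distribution} \label{dense}

In Lemma \ref{dom1} the ratio $p/q$ grows with the size of the circuit, and this is the source of the
constant $16$ in Theorem \ref{inP}. We now prove a version in which the ratio is constant when $d=\Omega(m)$.

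\begin{theorem} \label{dom2}
There is a constant $c_0>0$ with the following property. Let $1\le d\le m/8$,
$\lambda:=\ln(em/d)$ and $0<q\le c_0/\lambda^2$. Let $x\in\bits^m$ have $8d$-wise independent
bits, each equal to $1$ with probability $q$, and let $\tau\in\bits^m$ be uniform. Then every monotone
circuit $C$ of size $s$ satisfies
$$
\prob[C(x)=1]\ \le\ \prob[C(\tau)=1]+O(s2^{-d/8})\ .
$$
\end{theorem}

If $x$ were fully independent, we could couple it with $\tau$ so that $x\le\tau$. We shall keep only
the low degree part of such a coupling. It is almost non-negative, and each gate then makes a small
error. The errors could double at every gate, so we reduce them after each gate by discarding
a few values of $x$ and of $\tau$.

Let $y$ be a $q$-random subset of $[m]$ and put
$\chi_S(y):=\prod_{i\in S}(y_i-q)/\sqrt{q(1-q)}$. These functions form an orthonormal basis.
Norms of functions on $\bits^m$ are taken with respect to $y$. We write $f^{=i}$, $f^{\le i}$ and $f^{>i}$
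for the parts of $f$ of the indicated degrees. For $q\le1/2$ and $f$ of degree at most $i$, hypercontractivity
\cite[Thm.10.21]{OD} gives
\begin{equation} \label{hyp}
\|f\|_4^2\ \le\ (3/\sqrt q)^i\,\|f\|_2^2\ .
\end{equation}
By the triangle inequality in $L_2$, applied to the squares of the coordinates, (\ref{hyp}) also holds for $f$ with values in a Euclidean
space.

The first lemma writes a smoothed non-negative function as a sum of squares of essentially low
degree. Approximating by low degree squares is the method of Lee, Raghavendra and Steurer \cite{LRS}, and Kothari
and Lin \cite{KL} obtain such squares by applying noise and taking matrix square roots. They bound
moments of the degree. We need exponential decay, and we get it by a different, inductive argument.

\begin{lemma} \label{squares}
Let $1<\gamma\le2$, $0<\beta<1$ and $R\geq1$ satisfy $12Rq\le(\gamma-1)\beta^2$. Let $z$ be the union of $y$
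with an independent $\beta$-random set, and let ${\bf e}(y)$ be the vector
$(R^{-|S|/2}\chi_S(y))_{S\subseteq[m]}$. Then for every $h:\bits^m\rightarrow[0,\infty)$ there is a
positive semidefinite matrix $\Gamma$ such that
$$
\E[h(z)\,|\,y]={\bf e}(y)^T\Gamma\,{\bf e}(y)\qquad\mbox{and}\qquad
\tr\Gamma^\gamma\le\E\,h(z)^\gamma\ .
$$
\end{lemma}

\prf
For positive semidefinite $P,A$ put
$\Delta(P,A):=\tr\big(P^\gamma-\gamma A^{\gamma-1}P+(\gamma-1)A^\gamma\big)$.

\medskip\noindent
{\bf Claim:} {\em $\Delta(P,A)\geq(\gamma-1)\,\tr\big(A^{\gamma-1}(\sqrt P-\sqrt A)^2\big)\geq0$.}

\smallskip
Both sides of the first inequality are linear combinations of terms $\tr(A^aP^b)$. Expand them in eigenbases of $A$ and $P$. Each side becomes the
sum of its scalar version over the pairs of eigenvalues, weighted by the squared inner products of the
eigenvectors. So it suffices to treat scalars. The case $A=0$ is clear. By homogeneity we may otherwise take $A=1$ and $P=r^2$.
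The difference of the two sides is then $r\big(r^{2\gamma-1}-1-(2\gamma-1)(r-1)\big)$, which is non-negative
by Bernoulli's inequality. This proves the claim.

\medskip
We proceed by induction on $m$, the case $m=0$ being trivial. Let $\Gamma_0,\Gamma_1$ be the matrices for the
restrictions of $h$ to $z_m=0$ and $z_m=1$. Put
$$
A:=(1-\beta)\Gamma_0+\beta\Gamma_1\ ,\quad B:=\Gamma_1\ ,\quad
M:=(1-q)A+qB\ ,\quad Z:=\sqrt B-\sqrt A\ .
$$
The matrices $A$ and $B$ represent $\E[h(z)\,|\,y]$ for $y_m=0$ and for $y_m=1$, respectively. Put
$$
V:=(1-q)\sqrt A+q\sqrt B\ ,\qquad W:=\sqrt{q(1-q)}\,Z\ .
$$
Then $V+\chi_{\{m\}}(y)W$ equals $\sqrt A$ if $y_m=0$ and $\sqrt B$ if $y_m=1$. Hence, with the block
matrix $J:=(V\ \ \sqrt R\,W)$, the matrix $\Gamma:=J^TJ$ represents $\E[h(z)\,|\,y]$. It has the same non-zero
eigenvalues as
$$
Y\ :=\ JJ^T\ =\ V^2+RW^2\ =\ M+(R-1)q(1-q)Z^2\ .
$$
We have $Z^2\preceq2(A+B)$, $Rq\le1$ and $\beta B\preceq A$, so
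$Y\preceq3(A+B)\preceq(6/\beta)A$. Powers with exponent in $(0,1]$ are operator monotone, and thus
$Y^{\gamma-1}\preceq(6/\beta)A^{\gamma-1}$. From $\Delta(M,Y)\geq0$ we now get
\begin{align*}
\tr Y^\gamma&\le\tr M^\gamma+\gamma\,\tr\big(Y^{\gamma-1}(Y-M)\big)\\
&\le\tr M^\gamma+(1-q)\,\frac{12Rq}\beta\,\tr(A^{\gamma-1}Z^2)\\
&\le\tr M^\gamma+(1-q)\,\beta\,\Delta(B,A)\ ,
\end{align*}
using the Claim in the last step. Further,
$$
\beta\Delta(B,A)\le(1-\beta)\Delta(\Gamma_0,A)+\beta\Delta(\Gamma_1,A)
=(1-\beta)\tr\Gamma_0^\gamma+\beta\,\tr\Gamma_1^\gamma-\tr A^\gamma\ ,
$$
and $\tr M^\gamma\le(1-q)\tr A^\gamma+q\,\tr B^\gamma$ by convexity. Together these give
$$
\tr\Gamma^\gamma\ \le\ (1-q)(1-\beta)\,\tr\Gamma_0^\gamma+\big(q+(1-q)\beta\big)\,\tr\Gamma_1^\gamma\ .
$$
The two coefficients are the probabilities of $z_m=0$ and $z_m=1$, so the induction hypothesis completes the proof.
\qed

We now define the coupling. Put $\beta:=(30^{-15}/4)^2$ and $c_0:=(\beta^2/400)^2$. Let $\pi$ be the distribution on
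$\bits^{15}$ which with probability $1/2$ gives $\overline0$, and otherwise gives a $\frac1{30}$-random set.
Let $\pi_1$ be concentrated on $\overline1$, and put $\pi_0:=(\pi-q\pi_1)/(1-q)$. This is a distribution and
$\pi_0(\overline1)\geq\sqrt\beta$.

For each $i\in[m]$ independently, draw two independent samples from $\pi_{y_i}$. Each of them has
the distribution $\pi$, so the probability that at least one is non-zero is at most $1/2$. In that case put $\tau_i:=1$.
Otherwise choose $\tau_i$ at random, with the bias that makes $\prob[\tau_i=1]=1/2$. The first samples form $15$ strings
$\omega_1,\dots,\omega_{15}\in\bits^m$, called the {\em first row}, and the second samples form the {\em second row}. Let $\xi$
consist of both rows and $\tau$. The following properties can be checked in each coordinate separately.

\begin{enumerate}
\item[(C1)] $\tau$ is uniform and $y\le\omega_a\le\tau$ for all $a$.
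\item[(C2)] Given $y$, the two rows are independent. The conditional distribution of $\xi$ does not change when
we swap the rows or permute the strings within a row.
\item[(C3)] Given $\tau$, the strings $\omega_1,\dots,\omega_{15}$ are independent and identically distributed. Indeed, the sample is
$\overline0$ if $\tau_i=0$. Since its distribution is $\pi$, it must be $\frac1{30}$-random if $\tau_i=1$.
\item[(C4)] Given $\omega_1$, the strings $y$ and $\tau$ are independent. Indeed, by (C1) each bit of $\omega_1$ determines
the corresponding bit of $y$ or that of $\tau$.
\item[(C5)] $\xi$ can be generated from the string $z$ of Lemma \ref{squares} without access to $y$. Indeed, the $i$-th coordinate of $\xi$
consists only of ones with probability $1$ if $y_i=1$, and with probability at least $\beta$ if $y_i=0$.
\end{enumerate}
For a function $h$ of $\xi$ define functions on $\bits^m$ by
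$$
Kh(y):=\E[h(\xi)\,|\,y]\ ,\qquad\Lambda h:=(Kh)^{\le2d}\ .
$$
We shall evaluate $\Lambda h$ at $x$. A function of degree at most $4d$ has the same mean and the same mean square
at $x$ as at $y$. This is the only property of $x$ that we use.

\begin{lemma} \label{pseudo}
Under the hypotheses of Theorem \ref{dom2} the following hold.
\begin{enumerate}
\item[(a)] $\E\,\Lambda h(x)=\E h$ and $\E\,\Lambda h(x)^2\le\E h^2$.
\item[(b)] If $h\geq0$ then $\E\min(\Lambda h(x),0)^2\le9\cdot4^{-d}\,\E h^2$.
\item[(c)] If $F$ is a Boolean function of the first row and $F'$ is the same function of the second row, then
$\E\big(\Lambda(FF')(x)-\Lambda F(x)^2\big)^2\le16\cdot4^{-d}$.
\end{enumerate}
\end{lemma}

\prf
Part (a) is clear. For (b) assume $\E h^2=1$. By (C5) we can apply Lemma \ref{squares} to $\E[h\,|\,z]$, with
$\gamma:=1+1/\lambda$ and $R:=\beta^2/(12q\lambda)$. We get $\tr\Gamma^\gamma\le1$. Write $\Gamma$ as the Gram
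matrix of vectors $v_S$, and put $v:=\sum_SR^{-|S|/2}\chi_Sv_S$. Then $Kh=|v|^2$ and
$\|v\|_4^2=\|Kh\|_2\le1$.

We have $\sum_S\Gamma_{S,S}^\gamma\le\tr\Gamma^\gamma\le1$. So for $i>d$ H\"older's inequality gives
$$
\sum_{|S|=i}|v_S|^2\ \le\ \binom mi^{1-1/\gamma}\ \le\ (em/d)^{i/\lambda}\ =\ e^i\ .
$$
By (\ref{hyp}) and the choice of $c_0$,
$$
\|v^{=i}\|_4^2\ \le\ \Big(\frac{3e}{R\sqrt q}\Big)^i\ =\
\Big(\frac{36e\lambda\sqrt q}{\beta^2}\Big)^i\ \le\ 4^{-i}\ .
$$
Hence $\|v^{>d}\|_4\le2^{-d}$. The function $P:=|v^{\le d}|^2$ is non-negative, has degree at most $2d$, and
$$
\|\Lambda h-P\|_2\ \le\ \|Kh-P\|_2\ \le\
\|v^{>d}\|_4\big(2\|v\|_4+\|v^{>d}\|_4\big)\ \le\ 3\cdot2^{-d}\ .
$$
The same bound holds at $x$, and $|\min(\Lambda h,0)|\le|\Lambda h-P|$ everywhere. This proves (b).

For (c) note that the squared correlation of $y_i$ and $z_i$ is at most $q/\beta$. By (C5), for any $h$ we thus have
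$\|(Kh)^{=i}\|_2^2\le(q/\beta)^i\,\E h^2$. By (\ref{hyp}), if $\E h^2\le1$ then $\|(Kh)^{=i}\|_4\le2^{-i}$, and so
$\|(Kh)^{>2d}\|_4\le4^{-d}$. Put $f:=KF$. Then $0\le f\le1$, and $K(FF')=f^2$ by (C2). Therefore
$$
\Lambda(FF')-(\Lambda F)^2\ =\ -\big(K(FF')\big)^{>2d}+f^{>2d}\big(2f-f^{>2d}\big)
$$
has $L_2$ norm at most $4\cdot4^{-d}$. Its degree is at most $4d$, so the same bound holds at $x$.
\qed

\noindent{\bf Proof of Theorem \ref{dom2} :}
Put $\alpha:=2^{-d/8}$. We may assume $\alpha\le1/100$, as the theorem is trivial otherwise. List the nodes
$g_1,g_2,\dots$ of $C$ in a topological order, with the variables and constants first and the output last. We define sets
$X_1\supseteq X_2\supseteq\dots$ and $\Sigma_1\supseteq\Sigma_2\supseteq\dots$ in $\bits^m$. Let $h_i$ be the
indicator of the event that $\tau\in\Sigma_i$ and $g_i(\tau)=0$. We shall ensure that
\begin{equation} \label{inv}
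\Lambda h_i(u)\le\alpha^6\quad\mbox{ for all }u\in X_i\mbox{ with }g_i(u)=1\ .
\end{equation}
Each gate will remove from the two sets parts of probability $O(\alpha)$, with respect to $x$ and to $\tau$, respectively.

For variables and constants take $X_i=\Sigma_i=\bits^m$. If $g_i$ is the $a$-th variable then by (C1)
$Kh_i$ is a multiple of $1-y_a$, so (\ref{inv}) holds. For constants it is trivial.

Let $g_i$ be a gate with inputs $g_a,g_b$. Let $h$ be the indicator of the event that $\tau\in\Sigma_{i-1}$ and $g_i(\tau)=0$. Put
$$
\varphi(\omega):=\E[h\,|\,\omega_1=\omega]\ ,\qquad
\Omega:=\{\omega\ |\ \varphi(\omega)>\alpha^2\}\ .
$$
Then $\prob[h=1\wedge\omega_1\notin\Omega]\le\alpha^2$. Obtain $\Sigma_i$ by removing from $\Sigma_{i-1}$ all $\tau$ with
$g_i(\tau)=0$ and $\prob[\omega_1\notin\Omega\,|\,\tau]>\alpha$. By Markov's inequality they have probability at
most $\alpha$.

Let $I_c$ be the indicator of $\omega_c\in\Omega$ and let $F:=\max_cI_c$. Let $F'$ be the same function of the second row, and put
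$B:=h_i(1-F)$ and $B':=h_i(1-F')$. By (C3) we have $\E B\le\alpha^{15}$. The following functions of $\xi$ are non-negative and
bounded by $15$:
\begin{itemize}
\item $h_a+h_b-h$ if the gate is $\wedge$, and both $h_a-h$ and $h_b-h$ if it is $\vee$,
\item $\varphi(\omega_1)-\alpha^2I_1$,
\item $F$ and $\sum_cI_c-F$,
\item $FF'+B+B'-h_i$.
\end{itemize}
Let $X_i$ consist of those $u\in X_{i-1}$ for which $\Lambda\psi(u)\geq-\alpha^7$ holds for each of these functions $\psi$, and also
$$
\Lambda(FF')(u)\le\Lambda F(u)^2+\alpha^7\qquad\mbox{and}\qquad\Lambda B(u)\le\alpha^7\ .
$$
Note that $4^{-d}=\alpha^{16}$. By Lemma \ref{pseudo} and Chebyshev's inequality, $x$ violates one of these conditions with probability
$O(\alpha)$.

Take $u\in X_i$ with $g_i(u)=1$, and evaluate all functions below at $u$. The first item in the list and (\ref{inv}) for the inputs of
the gate give $\Lambda h\le2\alpha^6+\alpha^7$. By (C4) we have $\Lambda(\varphi(\omega_1))=\Lambda h$, so the second item gives
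$\Lambda I_1\le3\alpha^4$. By (C2) all $\Lambda I_c$ are equal, so the third item gives $|\Lambda F|\le46\alpha^4$. By (C2) also
$\Lambda B'=\Lambda B$, and the last item gives
$$
\Lambda h_i\ \le\ (46\alpha^4)^2+4\alpha^7\ \le\ \alpha^6\ .
$$
This proves (\ref{inv}).

Finally let $g_i$ be the output, and let $\eta$ be the probability that $x\notin X_i$ or $C(x)=0$. By Lemma \ref{pseudo}(a),
(\ref{inv}) and the Cauchy--Schwarz inequality,
$$
\E h_i\ =\ \E\,\Lambda h_i(x)\ \le\ \alpha^6+\sqrt{\eta\,\E h_i}\ \le\
\alpha^6+(\eta+\E h_i)/2\ .
$$
So $\E h_i\le\eta+2\alpha^6$. Adding the probabilities of the removed sets, we get
$\prob[C(\tau)=0]\le\prob[C(x)=0]+O(s\alpha)$.
\qed

\section{The trade-off between size and negations} \label{trade}

Fix a large integer constant $a$ and put $q:=2^{-a}$. For $m\geq1$ put $r:=\lfloor qm/(4a)\rfloor$, and let $H$ be an
$r\times m$ Toeplitz matrix over ${\bf F}_2$. Call $x\in\bits^m$ an {\em $H$-pattern} if it is the bitwise conjunction of $a$
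vectors from the row space of $H$. Put $g_H(z)=1$ iff $z$ contains an $H$-pattern with at least $qm/2$ ones.

To avoid constructing a good matrix we make it a part of the input. Let strings $w$ of length
$\ell:=2n+\lceil\log(n+1)\rceil$ encode, in a natural way, all pairs $(m,H)$ with $m\le n$. Let $f_w(z_1,\dots,z_n)$ be
$g_H^{\vee\lfloor n/m\rfloor}$, ignoring the surplus variables, and let $f_w$ be $0$ if $w$ encodes no pair. With $2\ell$ new variables
$y_i^0,y_i^1$ define
$$
F_n\ :=\ \bigvee_{w\in\bits^\ell}\Big(f_w(z)\wedge\bigwedge_{i\le\ell}y_i^{w_i}\Big)\ .
$$
This is a monotone function of at most $7n$ variables. It is in NP, since one can guess $w$, a block and the $a$ vectors. Every $f_w$ is
a restriction of $F_n$.

\begin{theorem} \label{main}
Every circuit of size $s$ computing $F_n$ has at least
$$
\log n-\log\log(ns)-O(1)
$$
negations. Equivalently, circuits for $F_n$ with $t$ negations have size at least $2^{\Omega(n/2^t)}/n$.

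In particular, they have super-polynomial size if $t\le\log n-\log\log n-\omega(1)$.
\end{theorem}

\prf
Put $m:=c\lceil\log(ns)\rceil$, where $c$ is a constant that is large compared with $a$. If $m>n$ there is nothing to prove. Otherwise put
$N:=\lfloor n/m\rfloor$ and $d:=\lfloor q^2m/8\rfloor$.

For a random Toeplitz matrix $H$ and a fixed $v\neq0$, the vector $Hv$ is uniformly distributed. For large $a$ and $c$,
$$
\sum_{i\le8d}\binom mi\ \le\ 2^{(2a+2)q^2m}\ <\ 2^r\ .
$$
Hence there is $H$ in which any $8d$ columns are linearly independent. Fix such an $H$. Let $x$ be the conjunction of $a$ independent uniformly random vectors
from its row space, and let $\tau$ be uniform. The bits of $x$ are $8d$-wise independent and equal $1$ with probability $q$.

We verify the set-up conditions for $g_H$. By Chebyshev's inequality $\prob[|x|<qm/2]\le4/(qm)\le1/4$, which gives (\ref{c1}). There are
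at most $2^{ar}$ patterns, so
$$
\prob[g_H(\tau)=1]\ \le\ 2^{ar-qm/2}\ \le\ 2^{-qm/4}\ \le\ 1/(4n)\ ,
$$
which gives (\ref{c2}). We have $\ln(em/d)=O(a)$ while $q=2^{-a}$, so for large $a$ Theorem \ref{dom2} applies. Its error term is
$O(s2^{-d/8})\le1/n$, which gives (\ref{c3}).

A restriction of the given circuit computes $g_H^{\vee N}$. By Theorem \ref{chain} it has at least $\log N-4$ negations.
\qed

The next theorem shows that the exponent $n/2^t$ cannot be improved by more than a factor $O(t+1)$ without proving lower bounds for
unrestricted circuits. The construction combines that of Fischer \cite{Fis} with an extension of Berkowitz's \cite{Ber} treatment of
slice functions.

\begin{theorem} \label{upper}
Assume that a monotone function $f$ of $n$ variables has a circuit of size $s$, and let $2^t\le n$. Then $f$ has a circuit with $t$ negations
and of size $s\,n^{O(1)}\,2^{O((t+1)n/2^t)}$.
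\end{theorem}

\prf
Split the weights $0,\dots,n$ into at most $2^t$ intervals of length at most $w:=\lceil(n+1)/2^t\rceil$. The threshold functions separating
consecutive intervals have monotone circuits of polynomial size, and their values form a sorted string. A sorted string of $2^t-1$ bits can be
complemented using $t$ negations: negate the middle bit, use it to select the half that is still undetermined, and recurse. So we can compute
the indicators of all the intervals. It remains to find, for each interval, a monotone circuit that agrees with $f$ on it.

Let $k$ be the largest weight in the interval and let $j$ be any weight in it. For $S\subseteq[n]$ with $|S|\le k-j+1$ we construct a monotone
circuit $P_{j,S}$ which
\begin{itemize}
\item accepts all $z$ with $f(z)=1$, $|z|=j$ and $z\cap S=\emptyset$,
\item rejects all $z$ with $f(z)=0$, $|z|\le k$ and $z\supseteq S$.
\end{itemize}
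If $|S|=k-j+1$, let it test whether $|z\setminus S|\geq j$. Otherwise take a circuit of size $O(s+n)$ for $f(z\setminus S)$ in which only
variables are negated, and replace each $\neg z_i$, $i\notin S$, by $P_{j,S\cup\{i\}}$. On inputs of the first kind the replacements are at
least $\neg z_i$, so the output is $1$. On inputs of the second kind they are at most $\neg z_i$ and $f(z\setminus S)=0$, so the output is
$0$.

The circuit $\bigvee_jP_{j,\emptyset}$ agrees with $f$ on the interval. For each $j$ we used at most
$\sum_{i\le w}\binom ni\le2^{O((t+1)n/2^t)}$ sets $S$.
\qed

\section{Concluding remarks} \label{remarks}

By Theorem \ref{upper}, a super-polynomial lower bound for a monotone function and $\log n-O(1)$ negations would already be a lower bound
for general circuits. Theorem \ref{main} leaves open the range between this value and $\log n-\log\log n$. Disjoint copies do not
seem to help there. Having more than $n/\log n$ blocks forces blocks of fewer than $\log n$ variables, and every monotone function of such a block has a monotone
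circuit of size polynomial in $n$.

\medskip

The functions in Theorems \ref{avg} and \ref{main} are only shown to be in NP. Theorem \ref{inP} shows that the number of negations, and not the
hardness of the function, can be responsible for the lower bound: its function has polynomial size circuits with $\lceil\log(n+1)\rceil$
negations, but none with $O(\log\log n)$ fewer.

\medskip

The argument depends on there being fewer rectangles than steps in the chain. The local oracles arising in \cite{Kra} from proofs may have as many
rectangles as the circuit has gates. Our results therefore do not settle the lower bound problem posed there.

\end{document}
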